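\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand\R{\mathbb{R}}
\newcommand\X{\mathbf{X}}
\newcommand\g{\mathfrak{g}}
\newcommand\ttt{\mathfrak{t}}
\newcommand\nn{\mathfrak{n}}
\newcommand\HH{\mathcal{H}}
\newcommand\PP{\mathcal{P}}
\newcommand\JJ{\mathcal{J}}
\newcommand\KK{\mathcal{K}}
\newcommand\CC{\mathcal{C}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\res{res}
\DeclareMathOperator\tr{tr}

\begin{document}

\title{Hard Lefschetz for Hamiltonian GKM Manifolds and Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hard Lefschetz theorem and the Hodge--Riemann relations for every compact Hamiltonian GKM manifold, with no K\"ahler hypothesis. The result also holds for GKM symplectic stacks, and so extends McMullen's theorem on simple polytopes. It answers questions of Karshon and Tolman for GKM actions in all dimensions.
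\end{abstract}

\maketitle

\section{Introduction}

A Hamiltonian action of a torus on a compact connected symplectic manifold $(M,\omega)$ of dimension $2n$ is called \emph{GKM}, after \cite{GKM}, if it has two properties:
\begin{itemize}
\item There are finitely many fixed points.
\item At each fixed point, the $n$ weights are pairwise linearly independent.
\end{itemize}
Each weight then belongs to an invariant two-sphere which joins two fixed points, and the moment map draws the resulting graph with straight edges. For a toric manifold this graph is the one-skeleton of the Delzant polytope. Hoffman \cite{Hoffman} showed that simple polytopes which need not be rational are the moment polytopes of toric symplectic stacks, and suggested reading the geometry of these stacks from their polytopes. One deep result of this kind is older than the stacks themselves. McMullen \cite{McMullen} proved that the cohomology ring attached to any simple polytope satisfies the hard Lefschetz theorem and the Hodge--Riemann relations.

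One would like to know whether this positivity is special to polytopes, or is a general feature of moment maps. Karshon asked whether hard Lefschetz holds on every compact symplectic manifold with a Hamiltonian circle action whose fixed points are isolated. Tolman asked whether the even Betti numbers are at least unimodal \cite{BIRS}. We answer both questions for GKM actions. Theorem \ref{main} says that
\[
[\omega]^{n-2k}\colon H^{2k}(M;\R)\longrightarrow H^{2n-2k}(M;\R)
\]
is an isomorphism for all $k\le n/2$, and that the Hodge--Riemann relations hold. One may replace $[\omega]$ by any class which is positive on the invariant spheres, and $M$ by a GKM stack with an irrational moment graph. The questions for general circle actions are not settled here.

Hodge theory does not apply directly, since a GKM manifold need not have an invariant K\"ahler structure \cite{Tolman,Woodward}. Earlier results restrict the dimension or the order of the critical values. Cho and Kim proved hard Lefschetz for six-dimensional GKM manifolds with an index-increasing graph \cite{CKsix}. Luo proved unimodality up to dimension ten for GKM manifolds whose moment map is in general position \cite{Luo}. For circle actions, unimodality is known in dimension eight \cite{CKeight}, in dimension ten \cite{Choten}, and for index-increasing moment maps \cite{Choindex}.

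Our proof projects the graph to a plane and studies all the reduced spaces at once. The set of levels at which the Hodge--Riemann relations fail is compact, and we show that it has no outermost point. As in the Hartogs extension theorem, it is essential that one can walk around such a point, so the argument has no analogue for a circle. We carry it out on the graph alone, which is why rationality plays no role.

McMullen's theorem is an input to the proof. Morse theory and reduction on graphs are due to Guillemin and Zara \cite{GZ}, and our wall-crossing formula is that of Guillemin and Kalkman \cite{GK}. Lemma \ref{monotone} is modelled on the symplectic cut \cite{Lerman}, and Lemma \ref{blowup} is the usual small blow-up argument; compare \cite{AHK}. The computation behind Theorem \ref{convex} is a case of Griffiths' curvature formula \cite{Griffiths}, written in terms of $\mathfrak{sl}_2$ as in \cite{LL}. The new step is to use these tools to propagate positivity across the moment image.

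Section \ref{sec2} collects background, and Section \ref{sec3} passes from stacks to graphs. Sections \ref{sec4} and \ref{sec5} construct algebras for the reduced spaces and their resolutions. The main theorem is stated in Section \ref{sec6}. Sections \ref{sec7} and \ref{sec8} supply the two tools for its proof, which is completed in Section \ref{sec9}.

\section{Background on Lefschetz algebras, polyhedra and stacks}
\label{sec2}

\subsection*{Hodge--Riemann classes}

Let $R$ be a commutative graded real algebra with finite-dimensional pieces. Let $I\colon R^d\to\R$ be linear, and extend it by zero to the other degrees. The \emph{radical} consists of those $a$ with $I(aR)=0$. The quotient $A$ by the radical is the \emph{duality algebra} of $(R,I)$. It may be zero. For $\eta\in A^1$ and $k\le d/2$ put
\[
Q_k(a)=(-1)^kI(a^2\eta^{d-2k}),\qquad a\in A^k .
\]
We call $\eta$ a \emph{Hodge--Riemann class} if every $Q_k$ is nondegenerate, and is positive definite on the kernel of $\eta^{d-2k+1}$. Nondegeneracy is the hard Lefschetz property.

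Let $\pi_k$ be the positive index of $Q_k$; it can be computed on $R^k$. For a polynomial $b=\sum b_jq^j$, write $b^{[k]}=b_k-b_{k-1}+\cdots\pm b_0$.

\begin{lemma}\label{index}
Let $b$ be the Poincar\'e polynomial of $A$. Then $\eta$ is Hodge--Riemann if and only if $\pi_k\ge b^{[k]}$ for all $k\le d/2$, and in that case equality holds.
\end{lemma}

\begin{proof}
Since $Q_k(\eta a)=-Q_{k-1}(a)$, the negative index of $Q_k$ is at least $\pi_{k-1}$. Hence $\pi_k+\pi_{k-1}\le b_k=b^{[k]}+b^{[k-1]}$. If the inequalities in the statement hold, they are therefore equalities, and every $Q_k$ is nondegenerate. Moreover, the nondegenerate subspace $\eta A^{k-1}$ carries the whole negative index of $Q_k$. Its orthogonal complement, which is the kernel of $\eta^{d-2k+1}$, is then positive definite. Conversely, for a Hodge--Riemann class the same decomposition gives $\pi_k=b_k-\pi_{k-1}$.
\end{proof}

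So the Hodge--Riemann classes form an open set. A limit of such classes is Hodge--Riemann as soon as its forms $Q_k$ are nondegenerate.

\subsection*{Piecewise polynomials}

Let $Y$ be a real vector space of dimension $d$ with a Lebesgue measure. Let $P$ be a simple $d$-dimensional polyhedron with at least one vertex, in an affine space over $Y$. Its inner normal fan covers a convex cone $\sigma\subset Y^*$.

Let $\PP(P)$ be the algebra of continuous functions on $\sigma$ which are polynomial on each cone of the fan. Such a function is a family $f_z\in\Sym Y$, indexed by the vertices, such that $z-z'$ divides $f_z-f_{z'}$ for each bounded edge $zz'$. Let $\JJ(P)$ be the ideal of functions which vanish on $\partial\sigma$. Let $E_z$ be the product of $d$ vectors which point along the edges leaving $z$ and span unit volume. Put
\[
\int f=\sum_z \frac{f_z}{E_z},\qquad \varphi(P)=\sum_F(q-1)^{\dim F},
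\]
where $F$ runs over the nonempty faces, including $P$. We use the following standard facts, none of which needs rationality; see \cite{Brion}.

\begin{enumerate}
\item[(P1)] Choose an inner normal for each facet. The \emph{Courant function} of a facet is the piecewise linear function equal to $1$ on its normal and to $0$ on the other normals. These functions generate $\PP(P)$. The ideal $\JJ(P)$ is spanned by the monomials whose facets meet in a bounded face.

\item[(P2)] The sum $\int f$ is unchanged by refining the fan, and it is a polynomial if $f\in\JJ(P)$. If the fan of $\tilde P$ refines that of $P$, there is a $\PP(P)$-linear projection $\PP(\tilde P)\to\PP(P)$ which preserves $\int$. Its value at $z$ is $E_z\sum f_{\tilde z}/E_{\tilde z}$, summed over the maximal cones inside the cone of $z$. If $\partial\sigma$ is not subdivided, then the projection preserves boundary values, because a single term survives on each boundary facet.

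\item[(P3)] Choose a generic linear function which is bounded below on $P$. The monomials of the ascending faces at the vertices form a basis of $\PP(P)$ over $\Sym Y$. Those of the descending faces form a basis of $\JJ(P)$, and the two bases pair triangularly. So $\int$ pairs $\PP(P)/Y\PP(P)$ perfectly with $\JJ(P)/Y\JJ(P)$, and the latter space has Poincar\'e polynomial $\varphi(P)$.
\end{enumerate}

For a polytope, $H(P)=\PP(P)/Y\PP(P)$ is thus a duality algebra with Poincar\'e polynomial $\varphi(P)$. Now let $F$ be a bounded face of any $P$. By (P1), restriction to the vertices of $F$ maps $\PP(P)$ onto the $\Sym Y$-valued families which satisfy the divisibility conditions along the edges of $F$. The quotient of this algebra by $Y$ is $H(F)$.

\begin{theorem}[McMullen \cite{McMullen}; see also \cite{Timorin}]\label{mcmullen}
Let $P$ be a simple polytope and $a$ a point of its affine span. Then the family $(a-z)_z$ is a Hodge--Riemann class in $H(P)$.
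\end{theorem}

\subsection*{Hamiltonian stacks}

Let $(Z,\omega)$ be a compact connected presymplectic manifold with a Hamiltonian action of a torus $G$. Let $N\to G$ be an immersive homomorphism of abelian Lie groups. Assume that $N$ acts locally freely and that $\ker\omega$ is the tangent bundle to its orbits. Then $\X=[Z/N]$ is a Hamiltonian stack for the stacky torus $[G/N]$, whose Lie algebra is $\ttt=\g/\nn$ \cite{HS}. All our stacks are of this form. They include Hamiltonian manifolds, for which $N$ is trivial, and the toric stacks constructed in \cite[Section~9]{Hoffman}.

We write $H^*(\X)$ for the cohomology of the basic forms on $Z$. The equivariant basic cohomology is $H_G^*(Z)$, and if this is free over $\Sym\ttt^*$ then $H^*(\X)=H_G^*(Z)/\ttt^*H_G^*(Z)$ \cite{GT}. The components of the moment map are Morse--Bott functions with even indices and coindices, whose critical sets are presymplectic submanifolds \cite[Section~3.4]{LSconvex}.

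\section{GKM stacks and moment graphs}
\label{sec3}

A \emph{fixed point} of $\X$ is a leaf of $\ker\omega$ which is a $G$-orbit. Its isotropy algebra is identified with $\ttt$, so it has weights in $\ttt^*$. We take these to point into the local moment image.

\begin{definition}
The stack $\X$ is \emph{GKM} if it has finitely many fixed points and the weights at each are pairwise linearly independent.
\end{definition}

Let $w$ be a weight at $p$ and let $\xi\in\ker w$ be generic. The $\xi$-component of the moment map has a critical manifold through $p$ of transverse dimension two. On it, a generic component of the moment map has just one minimum and one maximum. So it contains exactly two fixed points. We call it an \emph{invariant sphere}.

Let $V=\R^2$, and grade $S=\Sym V$ with $V$ in degree one. Consider a finite connected $n$-valent graph $\Gamma$ with a point $\mu_p\in V$ for each vertex. For each edge $e=pp'$ let $w_{p,e}$ be a positive multiple of $\mu_{p'}-\mu_p\neq0$. Put $E_p=\prod_e w_{p,e}$ and
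\[
\HH=\{(\alpha_p)_p\mid \alpha_p\in S,\ w_{p,e}\text{ divides }\alpha_p-\alpha_{p'}\text{ for every edge }e=pp'\}.
\]
For $\xi\in V^*$, let $E_p^\xi$ be the product of the weights at $p$ on which $\xi$ is negative.

\begin{definition}
These data form a \emph{moment graph} if the following hold.
\begin{enumerate}
\item[(G1)] The weights at each vertex are pairwise independent.
\item[(G2)] For each edge $e=pp'$, each open side of the line $\R w_{p,e}$ contains as many weights at $p$ as at $p'$. Also, $1/E_p+1/E_{p'}$ has no pole along $w_{p,e}=0$.
\item[(G3)] For generic $\xi$, the Hilbert series of $\HH$ is $(1-q)^{-2}\sum_pq^{\deg E_p^\xi}$.
\end{enumerate}
\end{definition}

By (G2), the series in (G3) does not depend on the generic $\xi$, and $\int_\Gamma\alpha=\sum\alpha_p/E_p$ is a polynomial for $\alpha\in\HH$. Let $H(\Gamma)$ be the duality algebra of $\int_\Gamma\colon\HH^n\to\R$.

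For $\xi\ne0$, the \emph{level} of $p$ is $\xi(\mu_p)$. A \emph{$\xi$-component} is an edge whose ends have the same level, or a vertex which lies on no such edge.

\begin{lemma}\label{morse}
Let $c$ be a $\xi$-component of a moment graph. There is a homogeneous $\tau\in\HH$ which is a nonzero constant multiple of $E_p^\xi$ at each vertex $p$ of $c$, and which vanishes at all other vertices of the same or lower level.
\end{lemma}

\begin{proof}
Order the $\xi$-components by level, with $c$ last in its level. Filter $\HH$ by vanishing on initial segments. The graded piece belonging to a component $c'$ embeds in the module of families $(\alpha_p)_{p\in c'}$ which are divisible by $E_p^\xi$ and, if $c'$ is an edge, satisfy its congruence. With $\lambda=\deg E_p^\xi$, this module has Hilbert series $q^\lambda/(1-q)^2$ for a vertex and $(q^\lambda+q^{\lambda+1})/(1-q)^2$ for an edge. These add up to the series in (G3), as one sees by perturbing $\xi$. So every embedding is onto. Take a preimage of a nonzero element of lowest degree for $c$.
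\end{proof}

The same proof gives a converse. Given (G1) and (G2), the existence of the classes $\tau$ for one generic $\xi$ implies (G3), and these classes are then an $S$-basis of $\HH$.

\begin{proposition}\label{graph}
Let $\X$ be a GKM stack of dimension $2n\geq4$, and let $\eta\in H^2(\X)$ have positive integral over every invariant sphere. Then $\X$ has no odd cohomology. There are a moment graph $\Gamma$ and an isomorphism of algebras $H^{2*}(\X)\cong H^*(\Gamma)$ which preserves integrals and takes $\eta$ to $-\mu$.
\end{proposition}

\begin{proof}
The vertices are the fixed points and the edges are the invariant spheres. Choose a linear surjection $\ttt^*\to V$ which keeps the weights at each vertex pairwise independent, and a generic $\xi\in V^*\subset\ttt$. The corresponding component of the moment map has even indices, and each of its critical orbits has equivariant cohomology $\Sym\ttt^*$. So it is equivariantly perfect. Thus $H_G^*(Z)$ has a $\Sym\ttt^*$-basis of classes $\tau_p^\xi$. Here $\tau_p^\xi$ restricts at $p$ to the product of the negative weights, and vanishes at the other fixed points of the same or lower level. In particular $H_G^*(Z)\to H^*(\X)$ is onto, the odd cohomology vanishes, and $\Gamma$ is connected.

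The localization formula \cite{LSloc} reads $\int_\X\alpha=\sum_p\alpha_p/E_p$, where $E_p$ is a positive multiple of the product of the weights. We absorb the multiple into one weight. The classes $\tau^\xi_p$ and $\tau^{-\xi}_p$ pair triangularly, so $H^*(\X)$ is the duality algebra of $H_G^*(Z)$.

Let $e=pp'$ be an invariant sphere. It is fixed by a torus with Lie algebra $\ker w_{p,e}$. Hence $\alpha_p\equiv\alpha_{p'}$ modulo $w_{p,e}$ for every class $\alpha$, and the normal weights at $p$ and $p'$ agree modulo $w_{p,e}$. The Thom class $\Theta$ of the sphere has integral zero for degree reasons. This gives
\[
\frac1{E_p}+\frac1{E_{p'}}=\frac{\Theta_{p'}-\Theta_p}{\Theta_{p'}E_p},
\]
and (G2) follows. Lift $\eta$ to an equivariant class $\tilde\eta$ and set $\mu_p=-\tilde\eta_p$. Then $(\mu_{p'}-\mu_p)\Theta_p/E_p=\int_\X\tilde\eta\Theta>0$, so $\mu_{p'}-\mu_p$ is a positive multiple of $w_{p,e}$.

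Now project all the data to $V$. The images of the $\tau_p^\xi$ show that (G3) holds and that $H_G^*(Z)\to\HH$ is onto. This map preserves integrals of top degree, so the two duality algebras agree.
\end{proof}

\section{Local models}
\label{sec4}

In Sections \ref{sec4}, \ref{sec5}, \ref{sec7} and \ref{sec9}, $\Gamma$ is a moment graph of valence $d+2$, with $d\ge2$. We draw each edge as the segment between its ends. Segments may cross or overlap, and vertices may coincide.

For $x_0\in V$, let $\CC(x_0)$ consist of the vertices placed at $x_0$ and the edges which contain $x_0$ in their interior. Call $x_0$ \emph{regular} if $\CC(x_0)$ is empty. To each $c\in\CC(x_0)$ we attach a space $U_c$ with a measure, and vectors $w_1,\dots,w_m\in U_c$.
\begin{itemize}
\item If $c=p$ is a vertex, then $U_c=V$ with measure $|\det|$, and the $w_i$ are the weights at $p$.
\item If $c=e$ is an edge with an end $p$, then $U_c=V/\R w_{p,e}$ with measure $|\det(w_{p,e},\cdot)|$, and the $w_i$ are the images of the other weights at $p$.
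\end{itemize}
Any $\dim U_c$ of the $w_i$ form a basis. A class $\alpha\in\HH$ has a restriction $\alpha_c\in\Sym U_c$.

Send the standard basis $t_1,\dots,t_m$ of $\R^m$ to $w_1,\dots,w_m$. The kernel $Y_c$ has dimension $d$. Give it the measure whose product with that of $U_c$ is the standard one. Put
\[
P_c(x)=\Big\{z\in\R^m_{\ge0}\ \Big|\ \sum z_iw_i=x-x_0\text{ in }U_c\Big\},\qquad C_c=P_c(x_0).
\]
Let $\sigma_c\subset Y_c^*$ be the dual cone of $C_c$. It is generated by the restrictions $v_i$ of the coordinates. By (G2), the models given by the two ends of an edge differ by a permutation and a positive rescaling of the coordinates, and this identification preserves the measure on $Y_c$.

A vertex $z$ of $P_c(x)$ is \emph{ordinary} if it has $\dim U_c$ nonzero coordinates. Projection onto $Y_c$ along these coordinates then defines $\rho_z\colon\Sym\R^m\to\Sym Y_c$. There is at most one other vertex, which we call \emph{special}. It occurs when $x-x_0\in\R_{\ge0}w_i$ for some $i$ if $c$ is a vertex, and when $x$ is on the line of $c$ if $c$ is an edge.

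If there is no special vertex, then $P_c(x)$ is simple or empty, and $\rho^x(g)=(\rho_zg)_z$ belongs to $\PP(P_c(x))$. Here $\rho^x(t_i)$ is the Courant function of the facet $z_i=0$, or is zero if there is no such facet.

\begin{lemma}\label{faces}
Suppose $C_c\ne0$. Then every $P_c(x)$ has dimension $d$. The $v_i$ in a proper face of $\sigma_c$ are linearly independent, and that face is a cone of the normal fan of every $P_c(x)$. In particular, the restriction $\partial g$ of $\rho^x(g)$ to $\partial\sigma_c$ is independent of $x$.
\end{lemma}

\begin{proof}
A proper face is $\sigma_c\cap y^\perp$ for some nonzero $y\in C_c$, and it contains the $v_i$ with $y_i=0$. The $w_j$ with $y_j>0$ satisfy a positive relation, so they positively span $U_c$. Hence the remaining coordinates are independent on $Y_c$. It also follows that $P_c(x)$ contains a point with no zero coordinate, and a point with the same zero coordinates as $y$.
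\end{proof}

Choose a side of an edge $e$ with end $p$, and let $\xi=\pm\det(w_{p,e},\cdot)$ be positive on that side. For $\alpha\in\HH^d$ put
\begin{equation}\label{residue}
\res_e\alpha=\frac{\alpha_p(\xi)}{\prod_{e'\ne e}w_{p,e'}(\xi)} .
\end{equation}
By (G2) this does not depend on the end $p$. It changes sign with the side.

\begin{lemma}\label{wall}
Let $g\in\Sym^d\R^m$ lift $\alpha_c$. Let $e$ be equal to $c$, or an edge at $c$. When $x$ crosses $e$ to the chosen side, $\int\rho^x(g)$ increases by $\res_e\alpha$.
\end{lemma}

\begin{proof}
Let $c=p$ and $w_1=w_{p,e}$. The vertex $z$ with support $\{1,j\}$ appears if $\xi(w_j)>0$ and disappears if $\xi(w_j)<0$. The other vertices persist. Represent a generic point of $Y_c^*$ by $s\in(\R^m)^*$ with $s_1=0$, and put $s_i(u)=s_i+u\,\xi(w_i)$. If $u_j$ is the zero of $s_j(u)$, then at this point
\[
\rho_z(t_i)=s_i(u_j),\qquad E_z=|\xi(w_j)|\prod_{i\ne1,j}s_i(u_j).
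\]
So the increase is the sum of the finite residues of $g(s(u))\,du/\prod_{i\ne1}s_i(u)$. This is the coefficient of $1/u$ at infinity, which is \eqref{residue}. For $c=e$, omit the index $1$.
\end{proof}

For regular $x$, define $I_x\colon\HH^d\to\R$ by adding the $\res_e$ along a generic path from infinity to $x$. By Lemma \ref{wall} the sum around a vertex is zero, so the path does not matter. Let $A_x$ be the duality algebra of $(\HH,I_x)$. It plays the role of the cohomology of the reduced space at $x$, with symplectic class $x-\mu$.

If $\alpha$ vanishes at all vertices in an open half-plane containing $x$, then
\begin{equation}\label{vanish}
I_x(\alpha)=0 .
\end{equation}
Indeed, a path inside the half-plane crosses only edges with an end in it.

Call $x_0$ a \emph{boundary point} if $C_c=0$ for some $c\in\CC(x_0)$. Then some $\xi\in U_c^*$ is positive on all the $w_i$. The class of Lemma \ref{morse} has degree zero, so it is a nonzero constant. Thus every vertex outside $c$ has higher level, and $\CC(x_0)=\{c\}$.

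\section{Truncations}
\label{sec5}

The reduced space at $x_0$ should have one conical point for each $c\in\CC(x_0)$. In this section we define the algebras which result from cutting these points off. Fix a disc $O$ around $x_0$ which meets only edges through $x_0$, and contains no vertex placed elsewhere.

\begin{definition}
A \emph{truncation over $x\in O$, centred at $x_0$,} is a family $P=(P_c)_{c\in\CC(x_0)}$ of simple $d$-dimensional polyhedra $P_c\subset P_c(x)$ such that each $P_c(x)\setminus P_c$ is bounded.
\end{definition}

The fan of $P_c$ covers $\sigma_c$ and does not subdivide its proper faces. Let $R(P)$ be the graded algebra of triples $(\alpha,(g_c),(f_c))$ such that
\[
\alpha\in\HH,\qquad g_c\in\Sym\R^m\text{ lifts }\alpha_c,\qquad f_c\in\PP(P_c),\qquad f_c|_{\partial\sigma_c}=\partial g_c .
\]
Choose a regular $x'\in O$, and in degree $d$ put
\begin{equation}\label{functional}
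I(\alpha,g,f)=I_{x'}(\alpha)+\sum_c\Big(\int f_c-\int\rho^{x'}(g_c)\Big).
\end{equation}
Each bracket is a constant by (P2), and the sum is independent of $x'$ by Lemma \ref{wall}. Let $A(P)$ be the duality algebra. It depends only on the fans of the $P_c$.

Choose $a_c\in\R^m$ which lifts $x-x_0$ and depends linearly on it. The class of the truncation is
\[
\eta_P=\big(x-\mu,\ (a_c),\ (a_c-z)_{c,z}\big).
\]
Its last entry is the family of support functions $v\mapsto\max_{z\in P_c}v(a_c-z)$. We say that $P$ is \emph{Hodge--Riemann} if $\eta_P$ is.

If $x_0$ is regular, then $A(P)=A_x$ and $\eta_P=x-\mu$. If $x_0$ is a boundary point, take $x'$ below all the vertices in \eqref{functional}. This gives $I=\int f_c$, so $A(P)=H(P_c)$ and every truncation is Hodge--Riemann.

\begin{lemma}\label{refine}
Suppose $x_0$ is not a boundary point. Given finitely many polyhedra, each of which is some $P_c(x)$ or a truncation of one, there is a truncation $K_c$ of $C_c$ whose fan refines all of their fans.
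\end{lemma}

\begin{proof}
For each polyhedron over $x$, add $P_c(2x_0-x)$ to the list. Also add the cone $C_c$ with its apex cut off. The support function of the Minkowski sum vanishes on $\partial\sigma_c$. So the sum is $C_c$ with a bounded neighbourhood of the apex removed. By Lemma \ref{faces}, $C_c$ is simple away from its apex. A small generic displacement of the bounded facets therefore makes the sum simple, and it refines the fan.
\end{proof}

\begin{lemma}\label{size}
The Poincar\'e polynomial of $A(P)$, minus $\sum_c\varphi(P_c)$, depends only on the centre $x_0$.
\end{lemma}

\begin{proof}
This is clear at a boundary point. Otherwise, by Lemma \ref{refine}, it suffices to compare $P$ with a truncation $\tilde P$ whose fans are finer. Let $\KK_c$ be the kernel of the projection in (P2). Its elements vanish on $\partial\sigma_c$, so
\[
\PP(\tilde P_c)=\PP(P_c)\oplus\KK_c,\qquad \JJ(\tilde P_c)=\JJ(P_c)\oplus\KK_c,\qquad R(\tilde P)=R(P)\oplus\bigoplus_c\KK_c .
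\]
These sums are orthogonal for the pairings. By (P3), the pairing on $\KK_c/Y_c\KK_c$ is perfect, and this space has Poincar\'e polynomial $\varphi(\tilde P_c)-\varphi(P_c)$.
\end{proof}

Next we compare different centres. Let $x\in O\setminus\{x_0\}$. Assume that $x$ is not a boundary point and that the $P_c(x)$ are nonempty. The elements $e$ of $\CC(x)$ correspond to the special vertices of the polyhedra $P_c(x)$, where either $c=e$ or $c$ is an end of $e$. The tangent cone at the special vertex is $C_e$. In the second case the identification forgets the coordinate of $w_{c,e}$, and it preserves the measures.

Let $P'$ be a truncation over $x$, centred at $x$, which removes only points close enough to the apexes. Making the same cuts at the special vertices gives a truncation $P$ over $x$, centred at $x_0$.

\begin{proposition}\label{centre}
There is an isomorphism $A(P)\cong A(P')$ which preserves the functionals and takes $\eta_P$ to $\eta_{P'}$.
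\end{proposition}

\begin{proof}
We first treat regular $x$ by means of Lemma \ref{morse}. The general case then follows by counting dimensions.

Let $x$ be regular, so that $P_c=P_c(x)$ and $A(P')=A_x$. The triples $(\alpha,g,\rho^x(g))$ form a subalgebra $R_0$, on which $I=I_x(\alpha)$. It suffices to show that $R_0$ maps onto $A(P)$. If $x_0$ is a boundary point, this follows from (P1).

Otherwise, $R(P)=R_0+\bigoplus_c\JJ(P_c)$. Consider a monomial in $\JJ(P_c)$ whose facets $z_i=0$, $i\in J$, meet in a bounded face. The $w_i$ with $i\notin J$ have no nontrivial nonnegative relation, so they are all positive on some generic $\xi\in U_c^*$. The monomial is therefore a multiple of $\rho^x(g_c)$, where $g_c=\prod_{\xi(w_i)<0}t_i$.

Let $\tau$ be the class of Lemma \ref{morse} for $\xi$ and $c$, scaled so that $g_c$ lifts $\tau_c$. Any other $c'\in\CC(x_0)$ has a vertex outside $c$ of level at most $\xi(x_0)$. So $\tau_{c'}=0$, and we put $g_{c'}=0$. Choose a regular $x'\in O$ with $\xi(x')<\xi(x_0)$. Every vertex of $P_c(x')$ has a nonzero coordinate $z_i$ with $\xi(w_i)<0$, so $\rho^{x'}(g_c)=0$. Thus $(\tau,g,0)$ belongs to $R(P)$. Computing \eqref{functional} at $x'$ and using \eqref{vanish}, we see that it lies in the radical. Hence $(0,0,\rho^x(g))$ is congruent to an element of $R_0$. So are its multiples, since $R_0$ maps onto $\PP(P_c)$. This settles the regular case.

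For general $x$, let $R_1\subset R(P)$ be the subalgebra on which $(f_c)_z=\rho_z(g_c)$ at every ordinary vertex $z$ of each $P_c(x)$. Define $R_1\to R(P')$ by restricting $f_c$ to $\sigma_e$ and, when $c$ is an end of $e$, setting the variable $t_1$ of $w_{c,e}$ equal to zero. This homomorphism is onto, since a lift of $\alpha_e$ becomes a lift of $\alpha_c$ after adding a multiple of $t_1$. It takes $\eta_P$ to $\eta_{P'}$, up to a change in the lifts $a_e$. Such a change lies in the radical by (P2).

Let $x'$ be regular and close to $x$. For an element of $R_1$, the difference $f_c-\rho^{x'}(g_c)$ is supported in the cone $\sigma_e$ of the special vertex, and is zero if there is none. So the homomorphism preserves \eqref{functional}. Thus $A(P')$ is a quotient of the image of $R_1$ in $A(P)$.

The fans of $P_c$ and $P_c(x')$ agree outside $\sigma_e$. Inside it they are the fans of $P'_e$ and $P_e(x')$. Hence $\varphi(P_c)-\varphi(P_c(x'))=\varphi(P'_e)-\varphi(P_e(x'))$. Apply Lemma \ref{size} and the regular case at both centres. They show that $A(P)$ and $A(P')$ have equal dimension, so the two are isomorphic.
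\end{proof}

\section{Hard Lefschetz}
\label{sec6}

Here is the main result. It rests on Theorem \ref{reduced}, whose proof occupies the last three sections.

\begin{theorem}\label{main}
\begin{enumerate}
\item For every moment graph $\Gamma$, the class $-\mu$ is Hodge--Riemann in $H(\Gamma)$.
\item Let $\X$ be a compact connected Hamiltonian GKM manifold, or a GKM stack, of dimension $2n$. Let $\eta\in H^2(\X)$ be the symplectic class, or any class with positive integral over every invariant sphere. Then for $k\le n/2$ the map
\[
\eta^{n-2k}\colon H^{2k}(\X)\to H^{2n-2k}(\X)
\]
is an isomorphism, and $a\mapsto(-1)^k\int_\X a^2\eta^{n-2k}$ is positive definite on the kernel of $\eta^{n-2k+1}$ in $H^{2k}(\X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both parts are immediate for $n\le1$. For $n\geq2$, the second follows from the first by Proposition \ref{graph}.

Take a large triangle in $V$ with no side parallel to an edge of $\Gamma$. Let its vertices be $y_0,y_1,y_2$, with $\delta=\det(y_1-y_0,y_2-y_0)>0$. It is a moment graph with weights $y_j-y_i$. Form its product $\Gamma'$ with $\Gamma$, placing $(p,i)$ at $\mu_p+y_i$. Conditions (G1) and (G2) are inherited, and products of the classes of Lemma \ref{morse} give (G3). So $\Gamma'$ is a moment graph of valence $n+2$.

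The barycentre $x$ of the triangle is regular for $\Gamma'$. It can be reached by a path which crosses each edge $\{p\}\times y_0y_1$ once, and no other edge. With $\xi=\det(y_1-y_0,\cdot)$, formula \eqref{residue} gives
\[
I_x(\alpha)=\sum_p\frac{\alpha_{(p,0)}(\xi)}{\delta\,E_p(\xi)}=\frac1\delta\int_\Gamma\alpha|_{\Gamma\times\{0\}} .
\]
Restriction to $\Gamma\times\{0\}$ is onto, so $A_x\cong H(\Gamma)$. The class $x-\mu$ of $\Gamma'$ goes to $-\mu$, because $V$ lies in the radical of $\int_\Gamma$. Now apply Theorem \ref{reduced}.
\end{proof}

\begin{corollary}
The Betti numbers of a compact connected Hamiltonian GKM manifold, or GKM stack, of dimension $2n$ satisfy $b_0\le b_2\le\dots\le b_{2\lfloor n/2\rfloor}$.
\end{corollary}

\section{Local comparison}
\label{sec7}

Throughout this section the truncations are centred at a point $x_0$ which is not a boundary point.

\begin{lemma}\label{monotone}
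Let $P'$ and $P$ be truncations over the same point, with $P'_c\subset P_c$ for all $c$. If $P'$ is Hodge--Riemann, then so is $P$.
\end{lemma}

\begin{proof}
By openness we may move the bounded facets of $P'$ slightly inward, into general position. Then $P'$ arises from $P$ by successive cuts along hyperplanes which miss all vertices, and it suffices to treat one cut. So let $P_c=P'_c\cup P''$, where $P''$ is a simple polytope which meets $P'_c$ in a common facet $F$. Counting faces gives
\[
\varphi(P_c)=\varphi(P'_c)+\varphi(P'')-(1+q)\varphi(F).
\]
By Lemma \ref{size}, the Poincar\'e polynomials $b$ and $b'$ of $A(P)$ and $A(P')$ satisfy
\begin{equation}\label{betti}
b^{[k]}=b'^{[k]}+\varphi(P'')^{[k]}-\dim H^k(F).
\end{equation}

Consider pairs $(a',f'')\in R(P')\times\PP(P'')$ which take the same values at the vertices of $F$. Forgetting these vertices gives an element $a\in R(P)$, and this is a homomorphism of algebras. The pair of support functions goes to $\eta_P$. At a vertex of $F$, the products $E_z$ for $P'_c$ and for $P''$ are opposite. Hence $I(a)=I(a')+\int f''$, and so $Q_k(a)=Q_k(a')+Q_k(f'')$.

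Choose maximal positive definite subspaces $W'\subset R(P')^k$ and $W''\subset H^k(P'')$. Let $W\subset W'\oplus W''$ consist of the pairs with equal images in $H^k(F)$. Restriction to the vertices of $F$ is onto, so for such a pair the representative $f''$ can be chosen to agree with $a'$ at these vertices. Making this choice linearly, we map $W$ to a positive definite subspace of $R(P)^k$ of the same dimension. By Lemma \ref{index} and Theorem \ref{mcmullen}, $\dim W$ is at least the right side of \eqref{betti}. So $P$ is Hodge--Riemann by Lemma \ref{index}.
\end{proof}

\begin{lemma}\label{blowup}
Let $P$ be Hodge--Riemann and let $F$ be a bounded face of $P_c$. There is a Hodge--Riemann truncation contained in $P$ which misses $F$.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_s\ge0$ define the facets containing $F$. Replace $P_c$ by its intersection with $\{\sum\ell_i\ge\epsilon\}$. For $s=1$ the claim follows from openness, so let $s\ge2$.

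The new class is $\eta_P-\epsilon D$, where $D$ is the Courant function of the new facet. Let $\chi_1,\dots,\chi_s$ be the Courant functions on $P_c$ of the facets containing $F$, so that $D=\min\chi_i$. For $j\ge1$, the projection in (P2) takes $D^j$ to
\[
\chi_1\cdots\chi_s\sum_{i}\frac{\chi_i^{j-1}}{\prod_{l\ne i}(\chi_l-\chi_i)}
\]
at the vertices of $F$, and to zero elsewhere. So for $f\in\PP(P_c)$ of complementary degree,
\begin{equation}\label{segre}
\int D^jf=0\quad(1\le j<s),\qquad \int(-D)^sf=-\int_Ff,
\end{equation}
for a suitable Lebesgue measure on $F$.

Let $\Delta$ be a simplex of dimension $s-2$, so that $H(F\times\Delta)=H(F)[h]/(h^{s-1})$. Take $a\in R(P)^k$ and $\beta=\sum_{j=1}^{s-1}\beta_jh^{j-1}\in H^{k-1}(F\times\Delta)$. Lift the $\beta_j$ linearly to $\PP(P_c)$, and put
\[
a_\epsilon=a+\epsilon^{-s/2}\sum_{j=1}^{s-1}(-\epsilon D)^j\beta_j .
\]
Expand $I(a_\epsilon^2(\eta_P-\epsilon D)^{d-2k})$ in powers of $D$. By \eqref{segre}, the terms with $D^j$ for $0<j<s$ vanish. Those with $j\ge s$ tend to zero with $\epsilon$, except for the terms with $j=s$ which are quadratic in $\beta$. Therefore
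\[
Q_k(a_\epsilon)\longrightarrow Q_k(a)+(-1)^{k-1}\int_{F\times\Delta}\beta^2(\eta_P|_F+h)^{d-2k}.
\]
By Theorem \ref{mcmullen}, for small $\epsilon$ the index $\pi_k$ has grown by at least $\varphi(F\times\Delta)^{[k-1]}$. By Lemma \ref{size}, the Poincar\'e polynomial has grown by $(q+\dots+q^{s-1})\varphi(F)=q\,\varphi(F\times\Delta)$. Lemma \ref{index} completes the proof.
\end{proof}

\begin{proposition}\label{stable}
Suppose some truncation over $x_1\in O$ is Hodge--Riemann. Then there are open sets $\mathcal N_c\subset\R^m$, containing the bounded faces of $P_c(x_1)$, with the following property. For all $x$ near $x_1$, there is a Hodge--Riemann truncation over $x$, and every truncation $P$ over $x$ with $P_c(x)\setminus P_c\subset\mathcal N_c$ for all $c$ is Hodge--Riemann.
\end{proposition}

\begin{proof}
A bounded face of $P_c(x_1)$ meets a truncation in a face or not at all. So repeated use of Lemma \ref{blowup} gives a Hodge--Riemann truncation $P'$ which misses all these faces. Extend the inequalities for the bounded facets of $P'_c$ to $\R^m$. They define a closed set $B_c$ with $P'_c=P_c(x_1)\cap B_c$.

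The inequalities $z_i\ge0$ with $v_i$ interior to $\sigma_c$ are strict on $P'_c$, and the others define its unbounded facets. Since $P'_c$ is simple, $P_c(x)\cap B_c$ has the same fan for $x$ near $x_1$. These polyhedra form a truncation which is Hodge--Riemann by openness. Let $\mathcal N_c$ be the complement of $B_c$ and apply Lemma \ref{monotone}.
\end{proof}

\section{Convexity}
\label{sec8}

\begin{theorem}\label{convex}
In any duality algebra $A$, each connected component of the set $\Omega\subset A^1$ of Hodge--Riemann classes is convex.
\end{theorem}

\begin{proof}
We show that a certain function is locally concave on $\Omega$, and then use it as a barrier. Fix bases of the spaces $A^k$, let $r=\lfloor d/2\rfloor$, and put
\[
\Psi(\eta)=\sum_{k\le r}\log|\det Q_k|.
\]

Let $L$ be multiplication by $\eta\in\Omega$. Complete it to an $\mathfrak{sl}_2$-triple with lowering operator $\Lambda$, so that $[L,\Lambda]=2k-d$ on $A^k$. For $a\in A^k$ with $L^{d-2k+1}a=0$, define
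\[
*L^ja=(-1)^k\frac{j!}{(d-2k-j)!}\,L^{d-2k-j}a .
\]
Then $*^2=1$ and $\Lambda=*L*$. By the Hodge--Riemann relations, $I(a\cdot*b)$ is an inner product.

Let $\ell$ be multiplication by any element of $A^1$. Its adjoint for this inner product is $\ell^\dagger=*\ell*$. The operator $*$ is the Weyl element $w=e^Le^{-\Lambda}e^L$ composed with $(-1)^{\deg}$, so $\ell^\dagger=-w\ell w^{-1}$. Since $\ell$ commutes with $L$ and has weight two, there is an equivariant map $\mathfrak{sl}_2\to\operatorname{End}A$ taking $L$ to $\ell$. Applying it to $-wLw^{-1}=\Lambda=-\frac12[[L,\Lambda],\Lambda]$ gives
\begin{equation}\label{adjoint}
\ell^\dagger=-\tfrac12[u,\Lambda],\qquad\text{where }u=[\ell,\Lambda].
\end{equation}

The operator $u$ has degree zero and is skew for the pairing $I(ab)$. By the Jacobi identity, $[u,L]=2\ell$. So, to first order in $t$, the operator $L+t\ell$ is the conjugate of $L$ by $e^{tu/2}$, which preserves the pairing. Derivatives in the direction $\ell$ are therefore given by $\Lambda'=\frac12[u,\Lambda]$ and
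\[
(\log|\det Q_k|)'=-\tr(u|A^k)=\tr(\Lambda\ell|A^k)-\tr(\Lambda\ell|A^{k-1}).
\]
Summing over $k$ gives $\Psi'=\tr(\Lambda\ell|A^r)$ throughout $\Omega$. Differentiating again and using \eqref{adjoint}, we obtain
\[
\Psi''=-\tr(\ell^\dagger\ell|A^r)\le0 .
\]

Let $\Omega_0$ be a component of $\Omega$. Consider the pairs $(\eta_0,\eta_1)\in\Omega_0\times\Omega_0$ whose segment lies in $\Omega$. They form a nonempty open set. On such a segment $\Psi\ge\min(\Psi(\eta_0),\Psi(\eta_1))$. So the forms $Q_k$ stay nondegenerate on any limit of these segments with ends in $\Omega_0$. By Lemma \ref{index} the limit segment lies in $\Omega$. The set of pairs is thus also closed, and is all of $\Omega_0\times\Omega_0$.
\end{proof}

\section{Global propagation}
\label{sec9}

\begin{theorem}\label{reduced}
For every regular $x\in V$, the class $x-\mu$ is Hodge--Riemann in $A_x$.
\end{theorem}

\begin{proof}
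Call $x\in V$ \emph{good} if it is a boundary point, or if some truncation over $x$ centred at $x$ is Hodge--Riemann. For regular $x$ this is the assertion of the theorem. We show first that the good points form an open set, and then that its complement is empty.

Let $x_0$ be a boundary point and $x\in O$. If $P_c(x)$ is empty, then $A_x=0$. Otherwise $x$ is a boundary point, or Proposition \ref{centre} applies. In the last case a small truncation centred at $x$ has the algebra and the class of a simple polytope. So $x$ is good in all cases.

Suppose $x_0$ is not a boundary point. Then neither is any $x\in O$. We claim that $x$ is good if and only if some truncation over $x$, centred at $x_0$, is Hodge--Riemann. Let $P'$ be a Hodge--Riemann truncation over $x$ centred at $x$. For $0<\lambda<1$, the dilate $\lambda P'$ contains $P'$, so it is Hodge--Riemann by Lemma \ref{monotone}. For small $\lambda$, Proposition \ref{centre} transfers it to the centre $x_0$. Conversely, given a Hodge--Riemann truncation over $x$ centred at $x_0$, Proposition \ref{stable} shows that small cuts at the special vertices also give one. Proposition \ref{centre} transfers this to the centre $x$. The claim follows. Together with Proposition \ref{stable}, it shows that the good points form an open set.

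Since $A_x=0$ far from the graph, the points which are not good form a compact set. Suppose this set is nonempty. Let $x_0$ be a point of it which is farthest from some fixed good point, and let $B$ be the closed disc about that good point with $x_0\in\partial B$. Then $x_0$ is not a boundary point. Choose a semicircle $\gamma\subset O\setminus B$ about $x_0$, whose ends $x_+$ and $x_-$ lie on the tangent line to $B$ at $x_0$. Every point of $\gamma$ is good.

Only finitely many fans occur among the $P_c(x)$. Choose $K_c$ as in Lemma \ref{refine}, refining all of them. For $\epsilon>0$, the Minkowski sums
\[
P^\epsilon_c(x)=P_c(x)+\epsilon K_c
\]
form a truncation $P^\epsilon(x)$ over $x$, with the same fans as the $K_c$. Its class $\eta_\epsilon(x)$ therefore lies in a fixed algebra $A(K)$, and depends continuously on $x$.

Extend the inner normals $v$ of the bounded facets of $K_c$ to $\R^m$. A point $z\in P_c(x)\setminus P_c^\epsilon(x)$ satisfies
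\[
v(z)<\min_{P_c(x)}v+\epsilon\min_{K_c}v
\]
for one of them. As $(x,\epsilon)\to(x_1,0)$, such points stay bounded and accumulate only on bounded faces of $P_c(x_1)$. So if $x_1\in\gamma$, the claim and Proposition \ref{stable} show that $P^\epsilon(x)$ is Hodge--Riemann for all $x$ near $x_1$ and all small $\epsilon$. By compactness, a single $\epsilon$ works along all of $\gamma$.

Thus $\eta_\epsilon(x_+)$ and $\eta_\epsilon(x_-)$ lie in the same component of the set of Hodge--Riemann classes in $A(K)$. By Theorem \ref{convex}, their midpoint is Hodge--Riemann. This midpoint is the class of the polyhedra
\[
\tfrac12\big(P^\epsilon_c(x_+)+P^\epsilon_c(x_-)\big)\subset P_c(x_0).
\]
They have the same fans as the $K_c$ and the same unbounded facet inequalities as the $C_c$, so they form a truncation over $x_0$. Hence $x_0$ is good, which is a contradiction.
\end{proof}

\end{document}
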